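\documentclass[11pt,twoside]{elsarticle}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage{latexsym}
\usepackage[english]{babel}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{example}[theorem]{Example}
\newproof{proof}{Proof}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathcal D}
\newcommand{\T}{\mathcal T}
\newcommand{\U}{\mathcal U}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{On the three-space problem for $L_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We choose signs on small intervals so that a given finite rank operator almost vanishes, a square function stays under control, and half of a trace survives. This yields a dichotomy for operators from $L_p$, $1<p<\infty$, into quotients of $L_p$. It follows that for every closed subspace $Y$ of $L_p$, either $Y$ or $L_p/Y$ contains a complemented copy of $L_p$. On the other hand, for $p\ne2$ the space $L_p$ embeds into the direct sum of two superreflexive Orlicz spaces neither of which contains $L_p$. This settles, for $1<p<\infty$, both forms of the three-space problem that M.~Talagrand solved for $L_1$. The dichotomy also answers a question of D.~Dosev, W.~B.~Johnson and G.~Schechtman.
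\end{abstract}

\maketitle

\section{Introduction}

The three-space problem for $L_p$ asks whether a copy of $L_p$ in a Banach space $X$ must reappear in a given subspace $Y$ or in the quotient $X/Y$. For $p=2$ the answer is easily seen to be positive. For the other exponents, earlier work falls into two groups.

The first group concerns operators from $L_p$ into itself. If $L_p$ is a direct sum of two subspaces, then one of them is isomorphic to $L_p$; see \cite{ES} for $p=1$ and \cite{AEO} for $p>1$. W.~B.~Johnson, B.~Maurey, G.~Schechtman and L.~Tzafriri \cite[Section 9]{JMST} analysed the operators on $L_p$ that preserve a copy of $L_p$, and showed that every copy of $L_p$ in $L_p$ contains a complemented one. For $1<p<2$ every non-narrow operator on $L_p$ preserves a copy of $L_p$. This was stated in \cite[Theorem 4.12]{B} and proved in a stronger form in \cite{DJS}. These results rely on the operator having its values in $L_p$, so they do not apply to a general quotient map.

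The second group concerns arbitrary subspaces of $L_1$. J.~Bourgain and H.~P.~Rosenthal \cite{BR} proved that if $Y\subseteq L_1$ does not contain $L_1$, then $L_1/Y$ contains $\ell_1$. M.~Talagrand \cite{T} constructed a subspace $Y$ such that neither $Y$ nor $L_1/Y$ contains $L_1$. He also found two spaces without copies of $L_1$ whose direct sum contains $L_1$. To our knowledge, the corresponding questions for $1<p<\infty$, $p\ne2$, have remained unanswered.

\begin{problem}\label{prob:1}
Let $Y$ be a subspace of $L_p$. Does $L_p$ embed into $Y$ or into $L_p/Y$?
\end{problem}

\begin{problem}\label{prob:2}
Let $X$ be any Banach space containing $L_p$, and let $Y$ be a subspace of $X$. Does $L_p$ embed into $Y$ or into $X/Y$?
\end{problem}

A related question is open even for operators on $L_p$.

\begin{problem}\label{prob:3}(\cite[Remark 3.8]{DJS})
Let $p>2$, let $T$ be an $L_p$-strictly singular operator on $L_p$, and let $\eps>0$. Does every copy of $L_p$ in $L_p$ contain a further copy on which $T$ has norm less than $\eps$?
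\end{problem}

We answer Problems \ref{prob:1} and \ref{prob:3} positively and Problem \ref{prob:2} negatively (Theorem \ref{th:three}, Corollary \ref{cor:DJS} and Example \ref{ex}). The positive answer to Problem \ref{prob:1} extends to all subspaces of quotients of $L_p$ that contain $L_p$. We also show that for $1<p<2$ every $L_p$-strictly singular operator from $L_p$ into a quotient of $L_p$ is narrow (Theorem \ref{th:small}). The question of which range spaces have this property goes back to \cite{PP} and is discussed in \cite[Problem 1.6(a)]{R}.

The starting point is the method by which V.~Mykhaylyuk \cite{M} treated the sum of a narrow and a compact operator. One cuts the measure space into small pieces and recombines them with signs on which a finite rank operator is small. Compactness provides two signs with close images, and one passes to half their difference \cite[Propositions 3.1, 4.1 and Theorem 4.4]{M}. We use a randomized form of this step, applied to the norming functionals or the liftings of the signs.

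Several other ingredients are borrowed. Limits of square functions and blocking of the Haar system come from \cite{JMST}, the changes of density are in the manner of B.~Maurey \cite{Ma}, and the random measures are those of N.~J.~Kalton \cite{K1}. The non-embedding argument in Section 6 follows the methods developed for rearrangement invariant spaces in \cite{JMST,K2}; we give a direct proof of the case we need.

\section{Preliminaries}

All spaces are real, and subspaces of Banach spaces are closed unless called linear. Throughout, $1<p<\infty$, $1/p+1/q=1$, $L_r=L_r[0,1]$, and $|A|$ is the Lebesgue measure of $A$. The symbol $C_r$ stands for constants depending only on $r$.

A {\it sign on} $A$ is a function $x$ with $x^2=\one_A$. An operator $T\in\mathcal L(L_p,X)$ is {\it narrow} if for every $A$ of positive measure and every $\eps>0$ there is a mean zero sign $x$ on $A$ with $\|Tx\|<\eps$. It is {\it $L_p$-strictly singular} if it is not an isomorphism on any copy of $L_p$. The {\it identity of $L_p$ factors through} $T$ if $RTU$ is the identity of $L_p$ for some bounded operators $R$ and $U$. In that case $T$ is an isomorphism on $U(L_p)$, and $TU(L_p)$ is a complemented copy of $L_p$ in $X$.

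We write $QS_p$ for the class of spaces isomorphic to $X_0/Y_0$, where $Y_0\subseteq X_0$ are subspaces of $L_p$. This class is closed under subspaces and quotients, and the dual of a space in $QS_p$ belongs to $QS_q$. We identify $(L_p/Y)^*$ with $Y^\perp\subseteq L_q$.

Let $\D_n$ be the set of dyadic intervals of length $2^{-n}$, let $\D=\bigcup_n\D_n$, and let $P_n$ be the conditional expectation with respect to $\D_n$. By $h_I$ we denote the Haar function with $|h_I|=\one_I$. For $f=\sum a_Ih_I$ put $Sf=(\sum a_I^2\one_I)^{1/2}$. Clearly $|a_I|\le\|f\|_1/|I|$.

For $1<r<\infty$ the Haar system is unconditional in $L_r$, and the norms $\|f\|_r$ and $\|Sf\|_r$ are equivalent \cite[Section 2.c]{LT}. If $z_1,\dots,z_n$ are combinations of disjoint sets of Haar functions, then Khintchine's inequality gives
\begin{equation}\label{eq:block}
\Big\|\sum z_k\Big\|_r\le C_r\Big\|\Big(\sum z_k^2\Big)^{1/2}\Big\|_r .
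\end{equation}

For $\T\subseteq\D$ let $H_r(\T)$ be the closed span of $\{h_I:I\in\T\}$ in $L_r$. We call $\T$ {\it thick} if the points lying in infinitely many $I\in\T$ form a set of positive measure. By the Gamlen--Gaudet theorem \cite{GG}, $H_r(\T)$ is then isomorphic to $L_r$. A {\it tree with root} $B\in\D$ is a set of dyadic subintervals of $B$ which contains, together with $I$, every dyadic interval between $I$ and $B$.

We use two facts on almost everywhere convergence.
\begin{itemize}
\item Every bounded sequence in $L_1$ has a subsequence such that the Ces\`aro means of all its further subsequences converge a.e.\ to one and the same function (Koml\'os \cite{Ko}).
\item For any measurable $f_n\ge0$ there are $g_k\in{\rm conv}\{f_n:n\ge k\}$ converging a.e.\ to a function with values in $[0,\infty]$ \cite[Lemma A1.1]{DS}.
\end{itemize}

Fix a free ultrafilter $\U$ on $\mathbb N$. For a family $y=(y_A)_{A\in\D}$ of functions and a finite union $B$ of dyadic intervals, put
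$$
v_n(y,B)=\sum_{A\in\D_n,\ A\subseteq B}y_A^2 .
$$
If $r>2$ and $\sup_n\|v_n(y,[0,1])\|_{r/2}<\infty$, we call $y$ {\it bounded in $L_r$} and denote by $v(y,B)$ the weak limit of $v_n(y,B)$ in $L_{r/2}$ along $\U$. This limit is nonnegative and finitely additive in $B$.

\section{A property of signs on small intervals}

In this section $1<r<\infty$, $Z$ is a subspace of $L_r$, and $\beta$ is a bounded bilinear form on $L_p\times Z$.

A {\it packet} on $I\in\D$ is a finite family of pairs $(x_A,y_A)\in L_p\times Z$, indexed by distinct dyadic intervals $A\subseteq I$, such that $x_A=b_Ah_A$ and $\sum b_A^2\one_A=\one_I$. It has {\it order} $m$ if $|A|\le2^{-m}$ for all its indices. Its {\it square function} and its {\it trace} are
$$
\sigma=\Big(\sum_Ay_A^2\Big)^{1/2},\qquad {\rm tr}=\sum_A\beta(x_A,y_A).
$$
All random variables in this section have finitely many outcomes.

\begin{prop}\label{pr:half}
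Let $K$ be a bounded finite rank operator defined on $Z$, and let $M,\eps>0$. There is $m$ with the following property. For every packet of order $m$ on an interval $I$ with $\|\sigma\|_r\le M$, there are random numbers $\gamma_A\in\{-1,0,1\}$ such that $x=\sum\gamma_Ax_A$ and $y=\sum\gamma_Ay_A$ satisfy:

$(i)$ $\|Ky\|\le\eps$ for every outcome;

$(ii)$ $\E\beta(x,y)\ge\frac12{\rm tr}-\eps$ and $\E\|x\|_2^2\ge\frac12|I|-\eps$;

$(iii)$ $\E\|y\|_r^2\le C_rM^2$, and for almost every $t$ we have $\E y(t)^2\le\sigma(t)^2$ and $(\E|y(t)|^k)^{1/k}\le C_k\sigma(t)$ for all $k\ge2$.
\end{prop}

\begin{proof}
Let $\theta=(\theta_A)$ be independent uniform signs, and put $x^\theta=\sum\theta_Ax_A$ and $y^\theta=\sum\theta_Ay_A$. Then $Sx^\theta=\one_I$, and $\E\|y^\theta\|_r^2\le C_rM^2$ by Khintchine's inequality.

Take a large number $\rho$ and let $O=\{\theta:\|y^\theta\|_r>\rho\}$. Split the image under $K$ of the ball of radius $\rho$ into $L$ sets of diameter at most $\eps$. The number $L$ does not depend on the packet. According to the position of $Ky^\theta$, the complement of $O$ splits into at most $L$ cells. Let $\mathcal G$ be the algebra whose atoms are these cells and the single points of $O$.

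Given $\theta$, choose $\theta'$ uniformly from the atom of $\mathcal G$ containing $\theta$, and put $\gamma=\frac12(\theta-\theta')$. Then $(i)$ holds. The pair $(\theta,\theta')$ is exchangeable, so $\theta'$ is uniform as well. Hence $(iii)$ follows from the triangle inequality and Khintchine's inequality.

Let $\bar x=\E(x^\theta|\mathcal G)$. Expanding and using exchangeability, we get
\begin{equation}\label{eq:half}
\E\beta(x,y)=\tfrac12\big({\rm tr}-\E\beta(\bar x,y^\theta)\big),\qquad
\E\|x\|_2^2=\tfrac12\big(|I|-\E\|\bar x\|_2^2\big).
\end{equation}
For a cell $F$, Bessel's inequality gives $\sum_A\E(\theta_A|F)^2\le1/\mathbb P(F)$. The $x_A$ are orthogonal and $\|x_A\|_2^2\le2^{-m}$, so $\E(\|\bar x\|_2^2\one_F)\le2^{-m}$. Therefore
$$
\E\|\bar x\|_2^2\le L2^{-m}+\mathbb P(O)\le L2^{-m}+C_rM^2\rho^{-2}.
$$
This is as small as we wish if we choose first $\rho$ and then $m$.

Since $S\bar x\le1$, we have $\|\bar x\|_{2p}\le C_p$ for every outcome. By H\"older's inequality, $\E\|\bar x\|_p^2$ is then also as small as we wish. Now $(ii)$ follows from \eqref{eq:half} and the Cauchy--Schwarz inequality.
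$\Box$\end{proof}

Let $\mathcal H$ be a linear subspace of $L_p\times Z$, let $\T\subseteq\D$, let $W_I\in L_r$ be nonnegative for $I\in\T$, and let $\delta\ge0$. Consider the following condition.

\medskip
$(*)$ For all $I\in\T$, $m\in\mathbb N$ and $\eps>0$ there is a packet of order $m$ on $I$, consisting of pairs from $\mathcal H$, with $\|(\sigma-W_I)_+\|_r\le\eps$ and ${\rm tr}\ge\delta|I|$.

\begin{prop}\label{pr:block}
Assume $(*)$ and let $\eta>0$. Then there are pairs $(x_I,y_I)\in\mathcal H$, $I\in\T$, such that:

$(a)$ the $x_I$ are combinations of disjoint finite sets of Haar functions, $Sx_I\le\one_I$ and $\|x_I\|_2^2\ge|I|/4$;

$(b)$ $\sum_{I\ne J}|\beta(x_I,y_J)|/(|I||J|)\le\eta$, and if $\delta>0$ then $\beta(x_I,y_I)\ge\delta|I|/4$;

$(c)$ for all finitely supported scalars $(a_I)$,
$$
\Big\|\sum a_Iy_I\Big\|_r\le C_r\Big\|\Big(\sum a_I^2W_I^2\Big)^{1/2}\Big\|_r+\eta\Big\|\sum a_Ih_I\Big\|_1 .
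$$
\end{prop}

\begin{proof}
Enumerate $\T$ and treat its intervals one at a time. Let $I$ be the current interval, and let $\eps=\eps_I\in(0,1)$ be small. Choose $m_0$ so large that all Haar functions used at earlier steps lie in the range of $P_{m_0}$. Fix a large integer $N$. It will depend only on $\eps$, $\|W_I\|_r$, $\|\beta\|$, $p$ and $r$.

For $j=1,\dots,N$ we construct independent random pairs $(x_j,y_j)$ and integers $m_j>m_{j-1}$. Let $\mathcal F$ be the finite set consisting of the pairs $(x_J,y_J)$ already chosen and of all outcomes of $(x_i,y_i)$ for $i<j$. Apply Proposition \ref{pr:half} with $M=\|W_I\|_r+1$ to the operator
$$
Ky=\big(P_{m_{j-1}}y,\ (\beta(x',y))_{(x',y')\in\mathcal F}\big)
$$
and to a packet from $(*)$ of very large order, whose square function $\sigma_j$ satisfies $\|(\sigma_j-W_I)_+\|_r\le\eps/N$. We have $\|x_j\|_p\le C_p$, and $x_j$ involves only Haar functions of high order. So $\beta(x_j,y')$ is small for each of the finitely many $y'$. Finally choose $m_j$ large.

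In this way we can arrange that $(ii)$ and $(iii)$ hold for $(x_j,y_j)$ and that, for every outcome, $x_j=(P_{m_j}-P_{m_{j-1}})x_j$ and
\begin{gather}
\|y_j-z_j\|_r\le\eps/N,\quad\text{where } z_j=(P_{m_j}-P_{m_{j-1}})y_j,\label{eq:z}\\
|\beta(x',y_j)|+|\beta(x_j,y')|\le\eps/N^2\quad\text{for }(x',y')\in\mathcal F.\label{eq:off}
\end{gather}

Put $e=\sum_j(\sigma_j-W_I)_+$ and $G=\frac1N\sum_jy_j^2$. Then $\|e\|_r\le\eps$ and $\sigma_j\le W_I+e$, so $\E G\le(W_I+e)^2$. Let $k=\max(2,r/2)$. Property $(iii)$ and the Marcinkiewicz--Zygmund inequality give, pointwise,
$$
\big(\E|G-\E G|^k\big)^{1/k}\le C_rN^{-1/2}(W_I+e)^2 .
$$
Consequently $\E\big\||G-\E G|^{1/2}\big\|_r^r\le C_rN^{-r/4}M^r$. Moreover, the averages $\frac1N\sum\beta(x_j,y_j)$ and $\frac1N\sum\|x_j\|_2^2$ have variances $O(1/N)$, with constants depending only on $M$, $\|\beta\|$, $p$ and $r$. For large $N$, Chebyshev's inequality therefore gives an outcome for which
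$$
\big\||G-\E G|^{1/2}\big\|_r\le\eps,\quad
\frac1N\sum\beta(x_j,y_j)\ge\frac{\delta|I|}2-2\eps,\quad
\frac1N\sum\|x_j\|_2^2\ge\frac{|I|}2-2\eps .
$$
Fix this outcome and put $x_I=N^{-1/2}\sum x_j$ and $y_I=N^{-1/2}\sum y_j$.

If $\eps\le|I|/8$, then $(a)$ holds. By \eqref{eq:off} we have $\beta(x_I,y_I)\ge\delta|I|/2-3\eps$, and $|\beta(x_J,y_I)|+|\beta(x_I,y_J)|\le\eps$ for all earlier $J$. This gives $(b)$ if the numbers $\eps_I$ are small enough.

By \eqref{eq:z} and the choice of the outcome,
$$
\Big\|y_I-N^{-1/2}\sum z_j\Big\|_r\le\eps,\qquad
\Big(\frac1N\sum z_j^2\Big)^{1/2}\le W_I+e_I\quad\text{with }\|e_I\|_r\le3\eps .
$$
The functions $z_j$ arising at all the steps use disjoint sets of Haar functions. So \eqref{eq:block} yields
$$
\Big\|\sum a_Iy_I\Big\|_r\le C_r\Big\|\Big(\sum a_I^2W_I^2\Big)^{1/2}\Big\|_r+(3C_r+1)\sum|a_I|\eps_I .
$$
This gives $(c)$ provided that $(3C_r+1)\sum\eps_I/|I|\le\eta$.
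$\Box$\end{proof}

By $(a)$, the map $U:h_I\mapsto x_I$ satisfies $S(Uf)\le Sf$. Hence $U$ is bounded from $H_t(\T)$ to $L_t$, with norm at most $C_t$, for every $1<t<\infty$.

\begin{cor}\label{cor:factor}
Let $Y$ be a subspace of $L_p$ and $T\in\mathcal L(L_p,L_p/Y)$. Take $r=q$, $Z=Y^\perp$, $\mathcal H=L_p\times Z$ and $\beta(x,w)=\langle w,Tx\rangle$. Suppose that $(*)$ holds for a thick $\T$ and some $\delta>0$, and that there is $C$ such that
\begin{equation}\label{eq:upper}
\Big\|\Big(\sum a_I^2W_I^2\Big)^{1/2}\Big\|_q\le C\Big\|\Big(\sum a_I^2\one_I\Big)^{1/2}\Big\|_q
\end{equation}
for all finitely supported $(a_I)_{I\in\T}$. Then the identity of $L_p$ factors through $T$.
\end{cor}

\begin{proof}
Take $(x_I,y_I)$ from Proposition \ref{pr:block}. By $(c)$ and \eqref{eq:upper}, the map $h_I\mapsto y_I$ is bounded from $H_q(\T)$ to $Y^\perp$. By duality,
$$
R\xi=\sum_{I\in\T}\frac{\langle y_I,\xi\rangle}{|I|}\,h_I
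$$
defines a bounded operator from $L_p/Y$ to $H_p(\T)$.

By $(b)$, the operator $RTU$ on $H_p(\T)$ differs by at most $\eta$ in norm from a diagonal operator whose entries are at least $\delta/4$. By unconditionality, this diagonal operator has an inverse of norm at most $C_p/\delta$. So $RTU$ is invertible if $\eta$ is small. It remains to recall that $H_p(\T)$ is isomorphic to $L_p$.
$\Box$\end{proof}

\section{Non-narrow operators into a quotient of $L_p$}

We need two elementary lemmas. The first one passes from choices made separately for each sign to a linear choice.

\begin{lemma}\label{l:bessel}
Let $r\ge2$. Suppose that $y^\theta\in L_r$ and $\|y^\theta\|_r\le M$ for every $\theta\in\{-1,1\}^{\D_n}$. Put $y_A=\E\,\theta_Ay^\theta$, where $\theta$ is uniform. Then $\|\sum_{A\in\D_n}y_A^2\|_{r/2}\le M^2$.
\end{lemma}

\begin{proof}
By Bessel's inequality, $\sum y_A^2\le\E(y^\theta)^2$ pointwise. Now use the triangle inequality in $L_{r/2}$.
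$\Box$\end{proof}

\begin{lemma}\label{l:density}
Let $r>2$, let $y$ be bounded in $L_r$, and let $B\in\D$. For dyadic $I\subseteq B$ put
$$
W_I=v(y,I)^{1/2},\qquad \nu(I)=\int v(y,I)\,v(y,B)^{r/2-1}.
$$
If $\T$ is a tree with root $B$ and $\nu(I)\le\kappa|I|$ for all $I\in\T$, then for all finitely supported $(a_I)_{I\in\T}$,
$$
\Big\|\Big(\sum a_I^2W_I^2\Big)^{1/2}\Big\|_r^r\le2\kappa\Big\|\Big(\sum a_I^2\one_I\Big)^{1/2}\Big\|_r^r .
$$
\end{lemma}

\begin{proof}
Let $\T_0\subseteq\T$ be a finite tree containing the support of $(a_I)$. Those halves $J$ of members of $\T_0$ which are not in $\T_0$ form a partition of $B$. They satisfy $\nu(J)\le2\kappa|J|$, and $f=\sum a_I^2\one_I$ takes a constant value $f_J$ on each of them. By additivity and Jensen's inequality,
$$
\Big(\sum a_I^2W_I^2\Big)^{r/2}=\Big(\sum_Jf_Jv(y,J)\Big)^{r/2}\le v(y,B)^{r/2-1}\sum_Jf_J^{r/2}v(y,J).
$$
Integrating gives the claim.
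$\Box$\end{proof}

Every family $y$ produces packets. If $(\lambda_n)$ is a finitely supported probability vector on levels $n$ with $2^{-n}\le|I|$, then the pairs
\begin{equation}\label{eq:packet}
(\lambda_n^{1/2}h_A,\ \lambda_n^{1/2}y_A),\qquad A\in\D_n,\ A\subseteq I,\ \lambda_n>0,
\end{equation}
form a packet on $I$ with $\sigma^2=\sum\lambda_nv_n(y,I)$.

\begin{theorem}\label{th:small}
Let $1<p<2$, let $Y$ be a subspace of $L_p$, and let $T\in\mathcal L(L_p,L_p/Y)$ be non-narrow. Then the identity of $L_p$ factors through $T$.
\end{theorem}

\begin{proof}
There are $\delta>0$ and a set of positive measure such that $\|Tx\|\ge\delta$ for all mean zero signs $x$ on this set. After restricting $T$ and applying a measure isomorphism, we may assume that the set is $[0,1]$.

For $\theta\in\{-1,1\}^{\D_n}$ let $x^\theta=\sum_{A\in\D_n}\theta_Ah_A$. Choose $w^\theta\in Y^\perp$ of norm one with $\langle w^\theta,Tx^\theta\rangle\ge\delta$, and put $w_A=\E\,\theta_Aw^\theta\in Y^\perp$. By Lemma \ref{l:bessel}, the family $w=(w_A)_{A\in\D}$ is bounded in $L_q$, and $\|v(w,[0,1])\|_{q/2}\le1$.

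For a finite union $B$ of dyadic intervals and for large $n$, put
$$
c_n(B)=\sum_{A\in\D_n,\ A\subseteq B}\langle w_A,Th_A\rangle=\E\langle w^\theta,T(x^\theta\one_B)\rangle .
$$
Let $c(B)$ be the limit of $c_n(B)$ along $\U$. Then $c$ is finitely additive, $c([0,1])\ge\delta$, and $|c(B)|\le\|T\||B|^{1/p}$.

Define $W_I$ and $\nu$ as in Lemma \ref{l:density}, for the family $w$ and the root $[0,1]$. Then $\nu([0,1])\le1$. Choose $\kappa\ge1$ with $\|T\|\kappa^{-1/p}\le\delta/4$. Let $\T$ consist of those $I\in\D$ such that every dyadic $J\supseteq I$ satisfies
$$
\nu(J)\le\kappa|J|\qquad\text{and}\qquad c(J)\ge\delta|J|/2 .
$$

We check that $\T$ is thick. Let $F_k$ be the union of the intervals of $\T\cap\D_k$. Its complement is a finite disjoint union of intervals, each violating one of the two inequalities. Those violating the first have total length at most $1/\kappa$. The remaining ones contribute at most $\delta/2$ to $c([0,1])$. Hence
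$$
\delta\le\|T\|\kappa^{-1/p}+\delta/2+\|T\||F_k|^{1/p},
$$
so $|F_k|\ge(\delta/(4\|T\|))^p$. The sets $F_k$ decrease, and therefore $\T$ is thick.

Lemma \ref{l:density} gives \eqref{eq:upper}. For $I\in\T$ and any $m$, the point $(W_I^2,c(I))$ of $L_{q/2}\times\mathbb R$ lies in the weak closure of $\{(v_n(w,I),c_n(I)):n\ge m\}$. By Mazur's theorem it is a norm limit of convex combinations of these points. Since $|\sigma-W_I|\le|\sigma^2-W_I^2|^{1/2}$, the corresponding packets \eqref{eq:packet} verify $(*)$ with $\delta/4$ in place of $\delta$. Corollary \ref{cor:factor} completes the proof.
$\Box$\end{proof}

\section{A dichotomy and the three-space problem}

For $p>2$ Theorem \ref{th:small} fails, because a non-narrow operator may factor through $L_2$. The following statement holds for all exponents.

\begin{theorem}\label{th:dich}
Let $1<p<\infty$, let $Y$ be a subspace of $L_p$, let $Q:L_p\to L_p/Y$ be the quotient map, and let $T\in\mathcal L(L_p,L_p/Y)$. Then one of the following holds.

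$(A)$ The identity of $L_p$ factors through $T$.

$(B)$ For every $\eps>0$ there are a subspace $E\subseteq L_p$ isomorphic to $L_p$ and an operator $G\in\mathcal L(E,L_p)$ such that $\|G\|\le\eps$ and $QG=T|_E$.
\end{theorem}

\begin{proof}
First let $p\le2$. If $T$ is not narrow, then $(A)$ holds. This is Theorem \ref{th:small} for $p<2$; for $p=2$ it holds because $T$ is then a non-compact operator between Hilbert spaces.

If $T$ is narrow, we use the standard construction (see \cite[Proposition 2.19]{PR}). Take $\eps_I>0$ with $\sum\eps_I/|I|\le\eps$. Starting from $[0,1]$, choose mean zero signs $x_I$, $I\in\D$, with $\|Tx_I\|<\eps_I$, so that the signs indexed by the two halves of $I$ are supported exactly on $\{x_I=1\}$ and $\{x_I=-1\}$. They are isometrically equivalent to $(h_I)$. Let $E$ be their closed span, and let $Gx_I$ be a preimage of $Tx_I$ under $Q$ of norm less than $\eps_I$. Then $(B)$ holds.

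Now let $p>2$ and $s=p/2$. Call a family $g=(g_A)_{A\in\D}$ a {\it lifting} if it is bounded in $L_p$ and $Qg_A=Th_A$ for all $A$. Liftings exist: choose preimages of norm at most $2\|T\|$ of the vectors $T(\sum_{A\in\D_n}\theta_Ah_A)$ and apply Lemma \ref{l:bessel}. Put
$$
\delta^2=\inf\big\{\|v(g,B)\|_s\,|B|^{-2/p}:\ g\text{ is a lifting},\ B\in\D\big\}.
$$

{\it Case 1: $\delta=0$.} Given $\eps>0$, choose $g$ and $B$ with $\|v(g,B)\|_s^s\le\eps^p|B|$. Define $W_I$ and $\nu$ as in Lemma \ref{l:density}, so that $\nu(B)\le\eps^p|B|$. Let $\T$ be the largest tree with root $B$ on which $\nu(I)\le2\eps^p|I|$. The maximal dyadic subintervals of $B$ outside $\T$ have total length at most $|B|/2$, so $\T$ is thick.

Take $r=p$, $Z=L_p$, $\beta=0$ and $\mathcal H=\{(x,y):Tx=Qy\}$. By Mazur's theorem, the packets \eqref{eq:packet} built from $g$ verify $(*)$ with trace zero. Apply Proposition \ref{pr:block} with $\eta=\eps$. By $(c)$ and Lemma \ref{l:density}, the map $V:h_I\mapsto y_I$ has norm at most $C_p\eps$ on $H_p(\T)$. Also $QV=TU$.

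The map $U$ is bounded for both exponents $p$ and $q$. By $(a)$, $U^*U$ is diagonal with entries in $[1/4,1]$. Hence $\|f\|_p\le C_p\|Uf\|_p$ on $H_p(\T)$. Put $E=U(H_p(\T))$ and $G=VU^{-1}$. Then $QG=T|_E$ and $\|G\|\le C_p\eps$, which proves $(B)$.

{\it Case 2: $\delta>0$.} We verify the assumptions of Corollary \ref{cor:factor} with $\T=\D$, in three steps.

{\it Step 1. Functionals adapted to one interval.} Fix $B\in\D$. The set of all $u\in L_s$ such that $u\ge v(g,B)$ for some lifting $g$ is convex, because the square is a convex function. It misses the open ball of radius $\delta^2|B|^{2/p}$. So there is $\varphi_B\in L_{s'}$ of norm one, where $s'=p/(p-2)$, such that
\begin{equation}\label{eq:phi}
\int\varphi_B\,v(g,B)\ge\delta^2|B|^{2/p}\quad\text{for every lifting }g.
\end{equation}
The set is stable under adding nonnegative functions, so $\varphi_B\ge0$.

Fix $\eta>0$ and $n$ with $2^{-n}\le|B|$. On families $(g_A)$ in $L_p$ indexed by $A\in\D_n$, $A\subseteq B$, consider the norm
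\begin{equation}\label{eq:norm}
\Big(\int\varphi_B\sum g_A^2\Big)^{1/2}+\eta\Big\|\Big(\sum g_A^2\Big)^{1/2}\Big\|_p .
\end{equation}
Let $d_n$ be its infimum over the families with $Qg_A=Th_A$.

We claim that $d_n>\frac12\delta|B|^{1/p}$ for all $n$ in a set from $\U$. Otherwise, for all $n$ in a set from $\U$, we could choose such families with norm at most $\frac34\delta|B|^{1/p}$. The second term of \eqref{eq:norm} keeps them bounded. Using a fixed lifting on all other intervals, we would obtain a lifting that violates \eqref{eq:phi}.

For $n$ as in the claim, the Hahn--Banach theorem gives a functional of norm one for \eqref{eq:norm} which vanishes on $Y$-valued families and equals $d_n$ on the families with $Qg_A=Th_A$. The map $(g_A)\mapsto((\varphi_B^{1/2}g_A),(\eta g_A))$ is an isometry into the $\ell_1$-sum of $L_2(\ell_2)$ and $L_p(\ell_2)$. So the components of this functional lie in $Y^\perp$ and have the form $\varphi_B^{1/2}\psi_A+\chi_A$, where
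$$
\sum\|\psi_A\|_2^2\le1,\qquad\Big\|\Big(\sum\chi_A^2\Big)^{1/2}\Big\|_q\le\eta .
$$
We multiply the functional by $|B|^{1/q}$.

Since $\U$ is a filter, we can do this for finitely many $B$ at once. We obtain levels $n_1<n_2<\dots$, with $n_k\ge k$, and the following data. For each $k$ and each $B$ with $|B|\ge2^{-k}$ there are $w_A^B\in Y^\perp$, indexed by $A\in\D_{n_k}$, $A\subseteq B$, such that
\begin{equation}\label{eq:wB}
\sum_A\langle w_A^B,Th_A\rangle\ge\frac{\delta|B|}2,\qquad
\Big(\sum_A(w_A^B)^2\Big)^{1/2}\le|B|^{1/q}(\varphi_B\rho_k^B)^{1/2}+e_k^B .
\end{equation}
Here $\rho_k^B,e_k^B\ge0$, $\int\rho_k^B\le1$ and $\|e_k^B\|_q\le2^{-k}$.

{\it Step 2. The functions $W_I$.} By Koml\'os' theorem and a diagonal argument, we may assume that for every $B$ the Ces\`aro means of $(\rho_k^B)_k$ converge a.e.\ to a function $\rho^B$. By Fatou's lemma, $\int\rho^B\le1$.

Note that $s'=q/(2-q)$. For every measurable $F$ and every $\rho\ge0$ with $\int\rho\le1$, H\"older's inequality gives
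$$
\int_F(\varphi_B\rho)^{q/2}\le\Big(\int_F\varphi_B^{s'}\Big)^{1-q/2}.
$$
By Vitali's theorem it follows that, for every fixed large $k_0$,
\begin{equation}\label{eq:vitali}
|B|^{1/q}\Big(\frac{\varphi_B}{L}\sum_{k=k_0+1}^{k_0+L}\rho_k^B\Big)^{1/2}\longrightarrow u_B:=|B|^{1/q}(\varphi_B\rho^B)^{1/2}
\end{equation}
in $L_q$ as $L\to\infty$. The same inequality gives $\|u_B\|_q^q\le|B|$.

For $2^{-m}\le|I|$ put $W_I^m=(\sum_{B\in\D_m,\,B\subseteq I}u_B^2)^{1/2}$. Let $f=\sum a_I^2\one_I$ be a finite sum, and let $m$ be large. Write $f_B$ for the value of $f$ on $B\in\D_m$. Since $q<2$,
$$
\int\Big(\sum_Ia_I^2(W_I^m)^2\Big)^{q/2}=\int\Big(\sum_{B\in\D_m}f_Bu_B^2\Big)^{q/2}\le\sum_{B\in\D_m}f_B^{q/2}|B|=\int f^{q/2}.
$$
In particular, $(W_I^m)_m$ is bounded in $L_q$. Let $W_I$ be its weak limit along $\U$. The norm of $L_q(\ell_2)$ is weakly lower semicontinuous, so \eqref{eq:upper} holds with $C=1$.

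{\it Step 3. The packets.} Fix $I$ and $\eps>0$. By Mazur's theorem there is a finite convex combination with $\|\sum_m\mu_mW_I^m-W_I\|_q<\eps/2$. Let $k_0$ exceed all the $m$ that occur and also the required order of the packet. For $k>k_0$ and $A\in\D_{n_k}$ with $A\subseteq I$, put
$$
w_A=\sum_m\mu_m\,w_A^{B_m(A)},
$$
where $B_m(A)$ is the interval of $\D_m$ containing $A$.

Form the packet \eqref{eq:packet} from these vectors, with weights $1/L$ on the levels $n_{k_0+1},\dots,n_{k_0+L}$. By \eqref{eq:wB} its trace is at least $\delta|I|/2$. By \eqref{eq:wB} and Minkowski's inequality, its square function is at most
$$
\sum_m\mu_m\Big[\Big(\sum_B|B|^{2/q}\,\frac{\varphi_B}L\sum_k\rho_k^B\Big)^{1/2}+L^{-1/2}\sum_B\sum_ke_k^B\Big],
$$
where $B\in\D_m$, $B\subseteq I$ and $k_0<k\le k_0+L$. By \eqref{eq:vitali}, this expression tends to $\sum\mu_mW_I^m$ in $L_q$ as $L\to\infty$. So $(*)$ holds with $\delta/2$ in place of $\delta$, and Corollary \ref{cor:factor} gives $(A)$.
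$\Box$\end{proof}

\begin{theorem}\label{th:three}
Let $1<p<\infty$ and let $X\in QS_p$ contain a copy of $L_p$. Then for every subspace $Y$ of $X$, either $Y$ or $X/Y$ contains a complemented copy of $L_p$. In particular, this holds for $X=L_p$.
\end{theorem}

\begin{proof}
Write $X=X_0/Y_0$ and $Y=Y_1/Y_0$, where $Y_0\subseteq Y_1\subseteq X_0\subseteq L_p$. Let $Q_i:L_p\to L_p/Y_i$ be the quotient maps, and let $j:L_p\to X$ be an isomorphic embedding.

Regarded as an operator into $L_p/Y_0$, the embedding $j$ cannot satisfy $(B)$. So it satisfies $(A)$, and $X$ contains a complemented copy of $L_p$. This applies to every space in $QS_p$ that contains $L_p$. It therefore suffices to embed $L_p$ into $Y$ or into $X/Y$.

Let $T$ be the composition of $j$ with the quotient map onto $X/Y=X_0/Y_1\subseteq L_p/Y_1$. If $T$ satisfies $(A)$, then $X/Y$ contains $L_p$.

Otherwise take $E$ and $G$ from $(B)$, with $\|G\|<\inf_{\|x\|=1}\|jx\|$. Then $j|_E-Q_0G$ is an isomorphic embedding of $E$ into $L_p/Y_0$. Its composition with the natural map $L_p/Y_0\to L_p/Y_1$ equals $T|_E-Q_1G=0$. Hence its range lies in $Y_1/Y_0=Y$.
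$\Box$\end{proof}

\begin{cor}\label{cor:quot}
A space $X\in QS_p$ contains a copy of $L_p$ if and only if it has a quotient isomorphic to $L_p$.
\end{cor}

\begin{proof}
Apply the first part of the preceding proof to $X$ and to $X^*\in QS_q$.
$\Box$\end{proof}

\begin{cor}\label{cor:DJS}
Let $1<p<\infty$ and $X\in QS_p$, and let $T\in\mathcal L(L_p,X)$ be $L_p$-strictly singular. For every $\eps>0$, every copy of $L_p$ in $L_p$ contains a further copy on which $T$ has norm less than $\eps$.
\end{cor}

\begin{proof}
Let $j$ be an isomorphism of $L_p$ onto the given copy. The operator $Tj$ does not satisfy $(A)$, so it satisfies $(B)$. Take the subspace $j(E)$, with $\|G\|$ small enough.
$\Box$\end{proof}

\section{An example, a question}

The assumption $X\in QS_p$ cannot be dropped from Theorem \ref{th:three}, even for a complemented subspace $Y$ of a superreflexive space.

\begin{example}\label{ex}
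Let $1<p<\infty$, $p\ne2$. There are superreflexive Orlicz spaces $L_{M_1}$ and $L_{M_2}$ on $[0,1]$ such that $L_p$ embeds into $L_{M_1}\oplus L_{M_2}$ but into neither summand.
\end{example}

\begin{proof}
Fix $0<\kappa<\min(p-1,|p-2|)$. Put $\omega(u)=\kappa\sqrt u\sin\sqrt u$ for $u\ge0$ and $\omega(u)=0$ for $u<0$. Let $\omega_1$ and $\omega_2$ be the positive and negative parts of $\omega$, and put
$$
M_i(t)=t^p\exp(-\omega_i(\log t)).
$$
The functions $\omega_i$ are $\kappa$-Lipschitz, so $M_i(t)/t^{p-\kappa}$ is nondecreasing and $M_i(t)/t^{p+\kappa}$ is nonincreasing. Thus $M_i$ is equivalent to a convex function and $L_{M_i}$ is superreflexive. Since $\max(M_1,M_2)(t)=t^p$, the map $f\mapsto(f,f)$ embeds $L_p$ into $L_{M_1}\oplus L_{M_2}$.

Let $M$ be either $M_1$ or $M_2$, and suppose that $T:L_p\to L_M$ is an isomorphic embedding. Put $s=p/2$, $s_\pm=s\pm\kappa/2$, and write $N(t)=M(\sqrt t)=t^sH(t)$. Then $0<H\le1$, the numbers $s_-$ and $s_+$ lie on the same side of $1$, and
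\begin{equation}\label{eq:growth}
\lambda^{s_-}N(t)\le N(\lambda t)\le\lambda^{s_+}N(t)\qquad(\lambda\ge1).
\end{equation}
Each $\omega_i$ is unbounded and Lipschitz, and vanishes on arbitrarily long intervals of the positive axis. So there are sequences $\tau_k\to\infty$ and $\tau_k'\to\infty$ such that
\begin{equation}\label{eq:osc}
H(\tau_ka)\to1\quad\text{and}\quad H(\tau_k'a)\to0\qquad\text{for every }a>0 .
\end{equation}
Below, $c$ and $C$ denote positive constants depending only on $T$ and $M$.

{\it Step 1. An additive family.} In $L_p$ and in $L_M$, Rademacher averages are equivalent to norms of square functions \cite[Theorem 1.d.6]{LT}. Hence $\|(\sum(Tx_i)^2)^{1/2}\|_M$ is equivalent to $\|(\sum x_i^2)^{1/2}\|_p$, uniformly over finite families. Put $y_A=Th_A$. For every finite union $B$ of dyadic intervals and every convex combination over sufficiently large levels,
\begin{equation}\label{eq:equiv}
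c|B|^{1/s}\le\Big\|\sum\lambda_nv_n(y,B)\Big\|_N\le C|B|^{1/s},
\end{equation}
where $\|u\|_N=\|\sqrt u\|_M^2$.

We claim that there are convex combinations, over levels tending to infinity, that converge in $L_N$ for all $I\in\D$ simultaneously. If $s>1$, this follows from the reflexivity of $L_N$ and Mazur's theorem.

If $s<1$, then \cite[Lemma A1.1]{DS} and a diagonal argument give combinations $f_k(I)$ converging a.e.\ to functions $u_I$. By Fatou's lemma, $u_I\in L_N$. The convex hull of the functions $d_k=|f_k(I)-u_I|$ is bounded in $L_N$ by \eqref{eq:equiv}. Suppose that $\int N(d_k)\ge\alpha>0$ along a subsequence. Since $d_k\to0$ a.e., we may pass to a further subsequence and find disjoint sets $F_k$ with $\int_{F_k}N(d_k)\ge\alpha/2$. Then \eqref{eq:growth} gives
$$
\int N\Big(\frac{d_1+\dots+d_L}L\Big)\ge\frac\alpha2\,L^{1-s_+}\to\infty,
$$
a contradiction. This proves the claim.

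The limits $u_B\ge0$ are finitely additive in $B$. By \eqref{eq:equiv} and \eqref{eq:growth},
\begin{equation}\label{eq:modular}
c\le\int N(\delta^{-1/s}u_B)\le C\qquad\text{whenever }\delta/2\le|B|\le2\delta .
\end{equation}

{\it Step 2. Random sets.} For almost every $t$, the map $I\mapsto u_I(t)$ defines a finite measure on the Cantor set $\{0,1\}^{\mathbb N}$. Let $a_1(t)\ge a_2(t)\ge\dots\ge0$ be the masses of its atoms, and let $d(t)$ be its diffuse mass. These functions are measurable, because $a_i(t)$ is the limit of the $i$-th largest of the numbers $u_I(t)$, $I\in\D_n$. Put $u=u_{[0,1]}=d+\sum a_i$.

Fix $0<\delta<1$ and put $\tau=\delta^{-1/s}$. Let $B_n$ be the random union of intervals of $\D_n$, each taken independently with probability $\delta$. Then $|B_n|\to\delta$ in probability. For almost every $t$, the variable $u_{B_n}(t)$ converges in distribution to
$$
\zeta(t)=\delta d(t)+\sum_ia_i(t)\xi_i,
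$$
where the $\xi_i$ are independent $\{0,1\}$-valued variables with mean $\delta$. Indeed, the first $L$ atoms eventually lie in different intervals, and the contribution of the other intervals has variance at most $u(t)a_{L+1}(t)+o(1)$.

Since $0\le u_{B_n}\le u$ and $N(\tau u)$ is integrable, \eqref{eq:modular} and dominated convergence give
\begin{equation}\label{eq:zeta}
c\le\int\E N(\tau\zeta)\le C\qquad(0<\delta<1).
\end{equation}

{\it Step 3. The contradiction.} Note that $\delta N(\tau a)=a^sH(\tau a)$. Considering the events on which exactly one of $\xi_1,\dots,\xi_L$ equals $1$, we get
$$
\E N(\tau\zeta)\ge(1-\delta)^{L-1}\sum_{i\le L}a_i^sH(\tau a_i).
$$
Let $\tau=\tau_k\to\infty$. By \eqref{eq:osc}, \eqref{eq:zeta} and Fatou's lemma, $\int\sum_ia_i^s\le C$. Dominated convergence now gives
\begin{equation}\label{eq:gap}
\int\sum_ia_i^sH(\tau_k'a_i)\to0 .
\end{equation}

Let $s<1$. By \eqref{eq:zeta} we have $\int N(\delta^{1-1/s}d)\le C$ for all $\delta$, which forces $d=0$. The function $N$ is subadditive, so
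$$
\E N(\tau\zeta)\le\sum_i\delta N(\tau a_i)=\sum_ia_i^sH(\tau a_i).
$$
Thus \eqref{eq:gap} contradicts the lower bound in \eqref{eq:zeta}.

Let $s>1$. Fix $t$ with $u(t)>0$ and put $b=\delta u(t)$. Write $\zeta=\zeta'+\zeta''$, where $\zeta''=\sum_{a_i>b}a_i\xi_i$. Since $e^x-1\le(e-1)x$ on $[0,1]$, we have $\E\exp(\zeta'/b)\le\exp(e-1)$. By \eqref{eq:growth}, it follows that $\E N(\tau\zeta')\le CN(\tau b)$.

The sum $\zeta''$ has fewer than $1/\delta$ terms. So the number $\ell=\sum_{a_i>b}\xi_i$ satisfies $\E(\xi_i\ell^{s_+})\le C\delta$ for each of these indices $i$. Moreover,
$$
N(\tau\zeta'')\le\ell^{s_+}\sum_{a_i>b}\xi_iN(\tau a_i).
$$
Combining the two estimates, we obtain
$$
\E N(\tau\zeta)\le C\Big(N(\delta^{1-1/s}u)+\sum_ia_i^sH(\tau a_i)\Big).
$$
Along $\tau=\tau_k'$ the integral of the right-hand side tends to $0$, by dominated convergence and \eqref{eq:gap}. This again contradicts \eqref{eq:zeta}.
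$\Box$\end{proof}

The inclusion $L_p\to L_{M_1}$ is non-narrow and $L_p$-strictly singular. So the assumption on the range space cannot be dropped from Theorem \ref{th:small} either.

The proof of Theorem \ref{th:dich} uses both the unconditionality of the Haar system and the special form of the norm of $L_p$. We do not know whether the latter is needed.

\begin{problem}
Let $X$ be a superreflexive rearrangement invariant space on $[0,1]$, and let $Y$ be a subspace of $X$. Does $X$ embed into $Y$ or into $X/Y$?
\end{problem}

\end{document}
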